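\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Sc}{\mathcal S}\newcommand{\N}{\mathcal N}\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}\newcommand{\Y}{\mathcal Y}\newcommand{\V}{\mathcal V}
\newcommand{\B}{\mathcal B}\newcommand{\im}{{\rm i}}
\newcommand{\jb}[1]{\langle #1\rangle}
\numberwithin{equation}{section}

\begin{document}
\title{Dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential, for all masses}
\author{Claude}
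\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the nonlinear Klein Gordon equation in $\R^3$ with a potential having any number of bound states. Bambusi and Cuccagna proved that small energy solutions are asymptotically free, assuming a Fermi golden rule and three nonresonance conditions on the mass and the frequencies. We remove the nonresonance conditions and allow degenerate Fermi golden rules of higher order. We then exhibit one residual set of potentials for which small solutions are asymptotically free for \emph{every} mass making the linear operator positive, and for \emph{every} smooth nonlinearity with a zero of finite order $p\ge3$ and at most energy critical growth. For these potentials no Fermi golden rule has to be assumed.
\end{abstract}

\section{Introduction}

Consider real solutions of
\begin{equation}\label{NLKG}
u_{tt}-\Delta u+Vu+m^2u+\beta'(u)=0,\qquad (t,x)\in\R\times\R^3,
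\end{equation}
where $V$ decays, $H=-\Delta+V+m^2$ is positive and $\beta'(u)=O(u^3)$. Each eigenvalue $\omega_j^2$ of $H$ gives periodic solutions of the linear equation. The nonlinearity is expected to destroy them, since it generates frequencies $\omega\cdot\mu>m$, which radiate.

This mechanism was found by Sigal \cite{Si}. Soffer and Weinstein \cite{SW} proved decay for one eigenvalue with $3\omega>m$; see also \cite{AS}. Bambusi and Cuccagna \cite{BC} proved scattering in the energy space for any number of eigenvalues. Their hypotheses (H3)--(H5) exclude, up to a certain order, the threshold resonances $\omega\cdot\mu=m$ and all integer relations between distinct frequencies. As soon as there is an eigenvalue, this leaves out infinitely many masses. Their hypothesis (H7), the Fermi golden rule (FGR), requires the lowest monomials with frequency above $m$ to radiate. They verify it for generic $\beta$, outside further exceptional masses, when $V$ decays exponentially and has simple eigenvalues. Lei, Liu and Yang \cite{LLY1,LLY2} later found the sharp decay rates for the cubic equation with localized data. See \cite{LP} for quadratic equations and \cite{CMS} for dimension one. All these works exclude resonances and assume a FGR.

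We prove scattering under a single nondegeneracy inequality, with no arithmetic condition on $(\omega,m)$ (Theorem \ref{main}). We then prove that for generic $V$ the inequality holds for all $m$ and all $\beta$ which are not flat at $0$, simultaneously (Theorem \ref{generic}).

There are three difficulties. First, when the frequencies are resonant or the FGR is degenerate, the equations of the discrete modes have no evident dissipative term. We use instead the bound on the radiation given by energy conservation, together with the Fourier transform in time. Second, a threshold resonance drives a wave with a tail $1/|x|$, for which the endpoint Strichartz estimate is not available. We place this wave in $L^4_tL^6_x$ and show that it leaves no energy behind. Third, the radiation coefficients depend in a complicated way on $m$ and $\beta$, and we must exclude cancellations for all values of these parameters. We show that cancellation imposes infinitely many independent conditions on $V$. The computation is made at potentials of limited smoothness, where it reduces to a Lie bracket identity.

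Several tools come from earlier work. The refined profiles of Section \ref{nf} were introduced, in nonresonant situations, by Cuccagna and Maeda \cite{CM,CMS}. Reading the damping from the equation of the radiation appears in \cite{KK,KM,CMS}. The double Duhamel argument is modelled on \cite{T}, and the transversality argument on \cite{U}. The use of Lie brackets is inspired by geometric control theory.

\section{Statement of the main results}

Our hypotheses on $V$ are those of \cite{BC}, whose numbering we keep. Fix $\sigma>0$.
\begin{itemize}
\item[(H1)] $V$ is real and smooth, all its derivatives are bounded, and $|\partial^\alpha V|\lesssim\jb x^{-5-\sigma}$ for $|\alpha|\le2$.
\item[(H2)] The equation $\Delta\phi=V\phi$ has no nonzero solution $\phi=O(\jb x^{-1})$.
\end{itemize}
A mass $m>0$ is \emph{admissible} if $H=-\Delta+V+m^2>0$. Then $H$ has absolutely continuous spectrum $[m^2,\infty)$ and finitely many eigenvalues $\omega_j^2$, with $0<\omega_1\le\dots\le\omega_n<m$. We call $m$ a \emph{threshold mass} if $m=\omega\cdot\mu$ for some $\mu\in\Z^n$. We write $g=\beta'$, $g_k=g^{(k)}(0)/k!$, and normalize $\beta(0)=0$.
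\begin{itemize}
\item[(H6*)] $g\in C^\infty(\R,\R)$, $|g'(u)|\lesssim\jb u^4$, and $g(u)=g_pu^p+O(u^{p+1})$ at $0$ with $p\ge3$, $g_p\ne0$.
\item[(H7*)] Inequality \eqref{FGR} of Section \ref{nondeg} holds for some $K$.
\end{itemize}

\begin{theorem}\label{main}
Let $m$ be any admissible mass and assume (H1), (H2), (H6*), (H7*). There are $\varepsilon_0,C>0$ such that, if $\epsilon=\|(u,u_t)(0)\|_{H^1\times L^2}<\varepsilon_0$, the solution of \eqref{NLKG} is global and
\[
\lim_{t\to\pm\infty}\|(u-u_\pm,\partial_tu-\partial_tu_\pm)(t)\|_{H^1\times L^2}=0,
\]
where $u_\pm$ solve $(\partial_t^2-\Delta+m^2)u_\pm=0$ with data of norm at most $C\epsilon$. On each half line $\pm t\ge0$ we have $u=A+v+w$, where $A(t)\to0$ in the Schwartz space and
\begin{equation}\label{bounds}
\|v\|_{L^\infty_tH^1\cap L^2_tW^{1/6,6}\cap L^5_tL^{10}}+\|w\|_{L^\infty_tH^1\cap L^4_tL^\infty}\le C\epsilon .
\end{equation}
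If $m$ is not a threshold mass, then $w=0$.
\end{theorem}

Let $\V$ be either the Fr\'echet space of potentials satisfying (H1), with the seminorms appearing there, or the real Schwartz space.

\begin{theorem}\label{generic}
There is a residual set $\V_0\subset\V$ with the following property. If $V\in\V_0$, then (H2) holds, and (H7*) holds for every admissible $m$ and every $\beta$ satisfying (H6*). In particular, the conclusions of Theorem \ref{main} hold for all these $m$ and $\beta$.
\end{theorem}

\begin{remark}
The set $\V_0$ does not depend on $m$ or $\beta$, while $\varepsilon_0$ and $C$ do. Theorem \ref{generic} covers $\beta'=\pm u^3,\pm u^4,\pm u^5$ at all the masses excluded in \cite{BC,LLY2}.
\end{remark}

\begin{remark}
Theorem \ref{main} allows multiple eigenvalues and any number of simultaneous resonances. If $m$ is not a threshold mass, it suffices that \eqref{NLKG} has no nonzero formal solution $\sum_{\lambda>0}e^{-\im\lambda t}U_\lambda(x)$ with Schwartz coefficients; see Proposition \ref{suff}. The obstruction may occur at an arbitrarily high order.
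\end{remark}

\begin{remark}
Some condition like $g_p\ne0$ is needed: if $n\ge1$ and $g$ vanishes near $0$, there are small periodic solutions. We do not treat other flat nonlinearities. Nor do we decide whether scattering holds for every $V$ satisfying (H1)--(H2).
\end{remark}

We write $\Sc=\Sc(\R^3,\C)$, $\jb{f,h}=\int fh\,dx$, $L^{2,s}=\jb x^{-s}L^2$, and $C_0$ for the continuous functions vanishing at infinity. We fix real orthonormal eigenfunctions $\varphi_j\in\Sc$. We let $P_d$ be the orthogonal projection onto their span, $P_c=1-P_d$ and $B=\sqrt H$. On finite dimensional spaces $\|\cdot\|$ is any Euclidean norm.

\section{Global well posedness and review of linear theory}

By (H6*), $|g'(u)|\lesssim u^2+u^4$. The standard contraction argument in $C_tH^1\cap C^1_tL^2\cap L^5_tL^{10}$ gives, for small data, a unique solution on an interval of fixed length. It conserves the energy
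\[
\mathcal E(u,u_t)=\tfrac12\|u_t\|_{L^2}^2+\tfrac12\jb{Hu,u}+\textstyle\int\beta(u)\,dx .
\]
Since $H>0$, the solution is global and $\|(u,u_t)(t)\|_{H^1\times L^2}\lesssim\epsilon$.

For an interval $I=[0,T]$ and a fixed $a\in(1,2)$, set
\[
\X=L^\infty_IH^1\cap L^2_IW^{1/6,6}\cap L^5_IL^{10},\qquad \Y=L^1_IL^2+L^2_IW^{1,6/5}+L^a_IL^{2,2}.
\]

\begin{lemma}\label{linear}
Assume (H1)--(H2). If $f=P_cf$ and $\im\dot f=Bf+P_cF$, then, uniformly in $T$,
\begin{equation}\label{str}
\|f\|_{L^\infty_IL^2}+\|B^{-1}f\|_\X\lesssim\|f(0)\|_{L^2}+\|F\|_\Y .
\end{equation}
For $G\in\Sc$, $j=0,1$ and $2\le q\le\infty$,
\begin{equation}\label{disp}
\|B^{-j}e^{-\im tB}P_cG\|_{W^{1,q}}\le C_G\jb t^{-3(1/2-1/q)} .
\end{equation}
Also $BP_c\Sc\subset\Sc$.
\end{lemma}

These facts are known. The wave operators of $-\Delta+V$ are bounded on $W^{k,q}$ for $k\le2$, $1\le q\le\infty$ \cite{Y}. So the flat Strichartz estimates, including the retarded endpoint estimate and the $L^5L^{10}$ estimate, transfer to $BP_c$. The flat dispersive estimate, applied to $H^3G$, gives \eqref{disp}. One also has $\|e^{-\im tB}P_cf\|_{L^2_tL^{2,-2}}\lesssim\|f\|_{L^2}$, and the remaining retarded estimates follow from the Christ--Kiselev lemma. See \cite[Section 6, Appendices A and C]{BC} and \cite{GV}.

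For $\lambda>m$ and $G\in\Sc$ define
\[
[G]_\lambda^2=\tfrac{2\lambda}{\pi}\Im\jb{(H-\lambda^2-\im0)^{-1}G,\bar G}.
\]
By the limiting absorption principle \cite{Ag}, $[\cdot]_\lambda$ is a Hilbertian seminorm and $[G]_\lambda$ is continuous in $\lambda$. By Stone's formula, for finite sums with bounded $c_l$,
\begin{equation}\label{stone}
\Big\|\sum c_l(B)P_cG_l\Big\|_{L^2}^2=\int_m^\infty\Big[\sum c_l(\tau)G_l\Big]_\tau^2d\tau .
\end{equation}

\section{Normal form}\label{nf}

In this section we assume (H1), (H2) and (H6*).

\subsection{The homological equation}

\begin{lemma}\label{homo}
Let $G\in\Sc$ and consider $(H-\lambda^2)\phi=G$.
\begin{itemize}
\item[(1)] If $0\le\lambda<m$ and $G\perp\ker(H-\lambda^2)$, there is a solution in $\Sc$.
\item[(2)] If $\lambda>m$ and $[G]_\lambda=0$, there is a solution in $\Sc$.
\item[(3)] If $\lambda=m$, there is a unique solution in $C_0$, denoted $(H-m^2)^{-1}G$. It is $O(\jb x^{-1})$ and has bounded derivatives.
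\end{itemize}
\end{lemma}
\begin{proof}
In (1), an $L^2$ solution satisfies $\phi=(-\Delta+m^2-\lambda^2)^{-1}(G-V\phi)$. This resolvent preserves each $L^{2,s}$, so by iteration $\phi\in L^{2,s}$ for all $s$. Elliptic regularity gives $\phi\in\Sc$.

In (2), let $\phi=(H-\lambda^2-\im0)^{-1}G$, $k^2=\lambda^2-m^2$ and $G_1=G-V\phi\in L^{2,4}$. Then $\phi=(-\Delta-k^2-\im0)^{-1}G_1$ and $\Im\jb{\phi,\bar G_1}=\Im\jb{\phi,\bar G}=0$. So the Fourier transform of $G_1$ vanishes on $|\xi|=k$. For such functions the free resolvent maps $L^{2,s}$ to $L^{2,s-1}$ when $s>1/2$ \cite[Theorem 3.2]{Ag}. We iterate as before.

In (3), $(-\Delta)^{-1}V$ is compact on $C_0$, with range in $\jb x^{-1}L^\infty$. By (H2), $1+(-\Delta)^{-1}V$ is injective, hence invertible.
\end{proof}

\subsection{The refined profile}

Let $z\in\C^n$. The \emph{frequency} of $z^\mu\bar z^\nu$ is $\omega\cdot(\mu-\nu)$. For a series $P$ in $(z,\bar z)$, $P_\lambda$ is its part of frequency $\lambda$. Set
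\[
\Phi^{(1)}=\sum(z_j+\bar z_j)\varphi_j,\qquad Y_0=-\im\sum\omega_j(z_j\partial_{z_j}-\bar z_j\partial_{\bar z_j}),
\]
so that $Y_0P_\lambda=-\im\lambda P_\lambda$.

\begin{proposition}\label{profile}
There are real formal series $\Phi,R$ with coefficients in $\Sc$, and scalar series $X_j$ of frequency $\omega_j$, such that, with $X=\sum(X_j\partial_{z_j}+\bar X_j\partial_{\bar z_j})$ and $Y=Y_0+X$,
\begin{equation}\label{prof}
Y^2\Phi+H\Phi+g(\Phi)=R,\qquad R=P_cR=\sum_{|\lambda|\ge m}R_\lambda .
\end{equation}
The series $\Phi-\Phi^{(1)}$, $X_j$, $R$ contain only terms of degree $\ge p$. For $\lambda>m$, $[\cdot]_\lambda$ is a norm on the span of the coefficients of $R_\lambda$.
\end{proposition}
\begin{proof}
For $\lambda>m$ fix an algebraic complement $\mathcal C_\lambda$, in $P_c\Sc$, of the null space of $[\cdot]_\lambda$. The part of \eqref{prof} of degree $d\ge p$ and frequency $\lambda\ge0$ is
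\[
(H-\lambda^2)\Phi^{(d)}_\lambda-2\im\lambda\sum_{\omega_j=\lambda}X^{(d)}_j\varphi_j+G=R^{(d)}_\lambda ,
\]
where $G$ is determined by the lower degrees. If $\lambda<m$, take $R^{(d)}_\lambda=0$ and let the $X_j^{(d)}$ cancel the component of $G$ in $\ker(H-\lambda^2)$. If $\lambda=m$, take $R^{(d)}_m=P_cG$. If $\lambda>m$, let $R^{(d)}_\lambda$ be the component of $P_cG$ in $\mathcal C_\lambda$. In each case we find $\Phi^{(d)}_\lambda$ by Lemma \ref{homo}(1)--(2), or by inverting $H-m^2$ on the range of $P_d$. Negative frequencies are obtained by conjugation.
\end{proof}

\subsection{The nondegeneracy assumption}\label{nondeg}

Given $K\ge p$, truncate $\Phi,X_j,R$ at degree $K$, keeping the notation. Then \eqref{prof} holds with $R+\mathcal R$ on the right, where $\mathcal R(z)=O(|z|^{K+1})$ in $\Sc$. Define
\[
W=-(H-m^2)^{-1}(R_m+R_{-m}),\qquad L=pg_p(\Phi^{(1)})^{p-1},\qquad S=R+LW .
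\]
The polynomial $S$ has coefficients in $\Sc$. If $m$ is not a threshold mass, then $R_m=0$ and $S=R$. Hypothesis (H7*) asks that, for some profile, some $K$ and some $c>0$,
\begin{equation}\label{FGR}
\sum_{\lambda>m}\sum_{k=0}^K[X^kS_\lambda(z)]_\lambda\ge c\big(|z|^K+|z|^{p-1}\|R_m(z)\|\big)\quad\text{for small }z.
\end{equation}
For $n=0$ the condition is empty.

To state simpler conditions, let $\D=\{1+j(p-1):j\ge1\}$. Let $M$ be the finite set of minimal elements, for the componentwise order, of $\{\mu\in\mathbb N_0^n:|\mu|\in\D,\ \omega\cdot\mu>m\}$. By minimality, if $\mu\in M$, $\nu\le\mu$ and $|\nu|\le|\mu|-p+1$, then
\begin{equation}\label{min}
\omega\cdot\nu\le m,\quad\text{with equality only if }|\nu|=|\mu|-p+1 .
\end{equation}
When the $\omega_j$ are rationally independent, define for these $\nu$, recursively,
\begin{equation}\label{rec}
\phi_{e_j}=\varphi_j,\qquad G_\nu=\sum_{k\ge p}g_k\sum_{\nu^1+\dots+\nu^k=\nu}\phi_{\nu^1}\cdots\phi_{\nu^k},
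\end{equation}
and $\phi_\nu=-(H-(\omega\cdot\nu)^2)^{-1}G_\nu$ for $|\nu|\ge2$. Here all $\nu^i\neq0$. The same formula defines $G_\mu\in\Sc$. Finally let $\Gamma=\{\omega\cdot\mu:0\ne\mu\in\mathbb N_0^n\}$.

\begin{proposition}\label{suff}
Each of the following implies (H7*).
\begin{itemize}
\item[(a)] $\sum_{\lambda>m}[S_\lambda(z)]_\lambda\gtrsim\sum_{\mu\in M}|z^\mu|$ for small $z$, for some $K\ge\max_M|\mu|$.
\item[(b)] The $\omega_j$ are rationally independent and $[G_\mu]_{\omega\cdot\mu}\ne0$ for all $\mu\in M$.
\item[(c)] $m$ is not a threshold mass, and \eqref{NLKG} has no nonzero formal solution $\sum_{\lambda\in\Gamma}e^{-\im\lambda t}U_\lambda$ with $U_\lambda\in\Sc$.
\end{itemize}
\end{proposition}

Condition (a) is the FGR of \cite{BC}, written for the profile instead of the Birkhoff normal form and only for degrees in $\D$. Here no nonresonance condition accompanies it.

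\begin{proof}
(a) The set $M$ contains a multiple of each $e_j$, so $|z|^K\lesssim\sum_M|z^\mu|$. A monomial of $R_m$ has modulus $|z^\kappa|$ with $|\kappa|\ge p$ and $\omega\cdot\kappa\ge m$. For each $j$, one of the indices $\kappa+le_j$, $1\le l\le p-1$, has length in $\D$, and so dominates an element of $M$. Hence $|z_j|^{p-1}|z^\kappa|\le\sum_M|z^\mu|$.

For the other two cases, let $P^h$ be the part of $P$ not containing $\bar z$. Since $\bar X_j$ has negative frequency, $(XP)^h=X^hP^h$, where $X^h=\sum X_j^h\partial_{z_j}$. Thus the untruncated series satisfy
\begin{equation}\label{hol}
\big(H+(X^h-\im\lambda)^2\big)\Phi^h_\lambda+g(\Phi^h)_\lambda=R^h_\lambda .
\end{equation}

(b) Here $X^h=0$. Let $K=\max_M|\mu|$, $\mu\in M$ and $\lambda=\omega\cdot\mu$. By \eqref{hol} and induction, for $\nu$ as in \eqref{min} the coefficient of $z^\nu$ in $\Phi+W$ is $\phi_\nu$. By \eqref{min}, a factor of frequency $m$ occurs in $G_\mu$ only in a product with exactly $p-1$ eigenfunctions. So $G_\mu$ is the coefficient of $z^\mu$ in $g(\Phi)+LW$. It differs from the coefficient of $z^\mu$ in $S$ by an element of $(H-\lambda^2)\Sc$, on which $[\cdot]_\lambda$ vanishes. All other monomials of frequency $\lambda$ have the form $z^\mu|z^\gamma|^2$ with $\gamma\ne0$. Hence $[S_\lambda]_\lambda\gtrsim|z^\mu|$, and (a) holds.

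(c) Let $\delta_sz=(s^{\omega_j}z_j)_j$. If $P$ has frequency $\lambda$, then $P^h$ is a polynomial and $P^h(\delta_sz)=s^\lambda P^h(z)$. Since $X_j^h$ depends only on the $z_l$ with $\omega_l<\omega_j$, the orbits of $X^h$ are polynomial in time. The set
\[
Z=\{z:(X^h)^kR^h_\lambda(z)=0\text{ for all }k\ge0,\ \lambda>m\}
\]
is closed and invariant under $\delta_s$ and under the flow of $X^h$. We claim that $Z=\{0\}$.

Otherwise, take a nonzero orbit $z(t)$ in $Z$. If it is constant, call it $z^*$. If not, let $\gamma=\max_j(\deg z_j)/\omega_j>0$ and $z^*=\lim_{t\to\infty}\delta_{t^{-\gamma}}z(t)$; then $X^h_j(z^*)=\lim t^{-\gamma\omega_j}\dot z_j(t)=0$. In both cases $0\ne z^*\in Z$ and $X^h$ vanishes at $z^*$. By \eqref{hol}, $U_\lambda=\Phi^h_\lambda(z^*)$ defines a formal solution. For $\lambda=\min\{\omega_j:z_j^*\ne0\}$ we have $U_\lambda=\sum_{\omega_j=\lambda}z_j^*\varphi_j\ne0$. This contradiction proves the claim.

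Let $\rho(z)=\max|z_j|^{1/\omega_j}$. By compactness, finitely many of the $(X^h)^kR^h_\lambda$ have no common zero on $\{\rho=1\}$. By homogeneity, at each $z$ one of them has seminorm $\gtrsim\rho^\lambda$. Take $K\ge\max(p,k,\lambda/\omega_1)$ for all these pairs $(k,\lambda)$, so that truncation does not change them. A monomial of frequency $\lambda$ containing $\bar z$ is $O(\rho^{\lambda+2\omega_1})$. Hence, for small $z$, some $[X^kR_\lambda]_\lambda$ is $\gtrsim\rho^\lambda\gtrsim|z|^K$.
\end{proof}

\section{Nonlinear estimates}

We prove Theorem \ref{main}. By time reversal it suffices to take $t\ge0$. Fix the profile and $K$ of (H7*), and define $\Y$ with $1/a=1/2+1/(2K)$.

The map $z\mapsto P_d(\Phi,Y\Phi)$ has the invertible linear part $(2\Re z_j,2\omega_j\Im z_j)_j$. So we can write
\[
u=\Phi(z)+\eta,\qquad u_t=Y\Phi(z)+\zeta,\qquad P_d\eta=P_d\zeta=0,
\]
with $z\in C^1$ and $|z|+\|\eta\|_{H^1}+\|\zeta\|_{L^2}\lesssim\epsilon$. Set $e=\dot z-Yz$ and $f=B\eta+\im\zeta$. Substituting in \eqref{NLKG} and applying $P_d$ and $P_c$, we obtain
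\begin{gather}
|e|\lesssim|z|^{K+1}+\|P_d(g(u)-g(\Phi))\|,\label{eqe}\\
\im\dot f=Bf+P_c\big(R+\mathcal R+g(u)-g(\Phi)+D(Y\Phi)e-\im BP_cD\Phi\,e\big).\label{eqf}
\end{gather}
The \emph{threshold wave} is
\[
w(t)=-\int_0^t\frac{\sin((t-s)B)}B(R_m+R_{-m})(z(s))\,ds .
\]
Then $f_w=Bw+\im\dot w$ solves $\im\dot f_w=Bf_w+R_m+R_{-m}$. Set $v=\eta-w=\Re B^{-1}(f-f_w)$ and $\alpha(t)=\|R_m(z(t))\|$. For $I=[0,T]$ let
\[
\N=\Big\||z|^K+|z|^{p-1}\alpha+\sum_{\lambda>m}\|R_\lambda(z)\|\Big\|_{L^2(I)} .
\]

\begin{theorem}\label{mainbounds}
For small $\epsilon$ and all $T$, we have $\N+\|e\|_{L^2(I)}+\|v\|_\X\le C\epsilon$.
\end{theorem}

The left side is continuous in $T$ and is $O(\epsilon)$ at $T=0$. So in the proof we may assume
\begin{equation}\label{boot}
\N+\|e\|_{L^2(I)}+\|v\|_\X\le\epsilon^{1/2}.
\end{equation}
All constants are independent of $T$ and $\epsilon$. A quantity is \emph{negligible} if for every $\delta>0$ it is at most $\delta\N+C_\delta\epsilon$.

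\subsection{Concentration in frequency}

Let $\varrho=\mathcal E(\Phi(z),Y\Phi(z))^{(p-1)/2}$, so that $\varrho\approx|z|^{p-1}$. By \eqref{prof},
\[
\tfrac d{dt}\mathcal E(\Phi,Y\Phi)=\jb{R+\mathcal R,Y\Phi}+O(|z||e|).
\]
Since $R=P_cR$ and $P_cY\Phi=O(|z|^p)$, \eqref{boot} and $p\ge3$ give
\begin{equation}\label{rho}
\|\varrho\|_{L^\infty(I)}+\|\dot\varrho\|_{L^2(I)}\lesssim\epsilon .
\end{equation}
We write $\hat b(\tau)=\int e^{\im\tau t}b(t)\,dt$.

\begin{lemma}\label{conc}
Let $P=O(|z|^p)$ be a polynomial of frequency $\lambda$, let $\chi=1$ or $\chi=\varrho$, and set $b_k=1_I\,\chi\,X^kP(z)$. For every $\delta>0$ and $0\le k<K$,
\[
\|\hat b_k\|_{L^2(|\tau-\lambda|\ge\delta)}\le C_\delta\epsilon,\qquad\|b_{k+1}\|_{L^2}\le\delta\|b_k\|_{L^2}+C_\delta\epsilon .
\]
\end{lemma}
\begin{proof}
The operator $X$ preserves frequencies. So on $I$ we have $\dot b_k=-\im\lambda b_k+b_{k+1}+r_k$, where $r_k=\dot\chi X^kP+\chi D(X^kP)e$ is $O(\epsilon)$ in $L^2(I)$. Hence
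\[
-\im(\tau-\lambda)\hat b_k=\hat b_{k+1}+\widehat{1_Ir_k}+O(\epsilon),
\]
where the last term comes from the endpoints of $I$ and is uniform in $\tau$. Since $X$ raises degrees, $X^KP=O(|z|^{K+1})$ and $\|b_K\|_{L^2}\lesssim\epsilon$. Dividing by $\tau-\lambda$ gives the first bound by downward induction on $k$. Using the identity on $|\tau-\lambda|<\delta$ gives the second.
\end{proof}

\subsection{Estimate of the threshold wave}

Let $r=4-2/p$. Since $\alpha\lesssim|z|^p$, we have $\alpha^{r/2}\lesssim|z|^{p-1}\alpha$, and so
\begin{equation}\label{alpha}
\|\alpha\|_{L^r(I)}\lesssim\N^{2/r}\le\epsilon^{1/4}.
\end{equation}
The strict inequality $r<4$ is essential in what follows.

\begin{lemma}\label{thr}
We have $\|w\|_{L^\infty_IW^{1,\infty}}\lesssim\epsilon$ and $\|w\|_{L^4_IW^{1,6}}\lesssim\epsilon^{1/4}$. The norm $\|\varrho(w-W(z))\|_{L^2_IW^{1,\infty}}$ is negligible. In particular, $\|\varrho w\|_{L^2_IW^{1,\infty}}\lesssim\N+\epsilon$.
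\end{lemma}
\begin{proof}
Expand $R_m$ in a basis of the span of its coefficients. It suffices to treat one term $P(z)G$, with $|P(z)|\lesssim\alpha$ and $G\in P_c\Sc$; the term $R_{-m}$ gives the conjugate. Put $b=1_IP(z)$ and $k(s)=-1_{s>0}B^{-1}\sin(sB)G$. The contribution to $w$ is $k*b$. By \eqref{disp},
\[
\|k(s)\|_{W^{1,\infty}}\lesssim\jb s^{-3/2},\qquad\|k(s)\|_{W^{1,6}}\lesssim\jb s^{-1}.
\]
The first two claims follow from Young's inequality, \eqref{alpha} and $r<4$.

For $\Im\tau>0$ we have $(H-\tau^2)\hat k(\tau)=-G$. Since $k\in L^1_sC_0$, letting $\tau\to m$ gives $\hat k(m)=-(H-m^2)^{-1}G$. So the contribution to $W$ is $\hat k(m)b$.

Extend $\varrho$ continuously by constants outside $I$, and let $1/q=1/2-1/r$, so that $q>4$. Interpolating the bounds in \eqref{rho} gives $\|\varrho-\varrho(\cdot-s)\|_{L^q}\lesssim\epsilon s^{2/q}$. Therefore
\[
\|\varrho\,(k*b)-k*(\varrho b)\|_{L^2W^{1,\infty}}\lesssim\epsilon\|b\|_{L^r}\int_0^\infty\jb s^{-3/2}s^{2/q}ds\lesssim\epsilon .
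\]
Next, with $b_0=\varrho b$,
\[
k*b_0-\hat k(m)b_0=\int k(s)\big(b_0(\cdot-s)-e^{\im ms}b_0\big)ds .
\]
By Plancherel and Lemma \ref{conc}, the bracket has $L^2$ norm $\lesssim\min(1,\delta s)\N+C_\delta\epsilon$. So the integral is $\lesssim\delta^{1/2}\N+C_\delta\epsilon$ in $L^2W^{1,\infty}$.
\end{proof}

\subsection{Estimate of the continuous variable}

\begin{lemma}\label{cont}
We have
\begin{equation}\label{eqf2}
\im\dot f=Bf+P_c(R+Lw+F),\qquad\|F\|_\Y\lesssim\epsilon,
\end{equation}
and $\|e\|_{L^2(I)}+\|v\|_\X\lesssim\N+\epsilon$.
\end{lemma}
\begin{proof}
The terms of \eqref{eqf} containing $\mathcal R$ or $e$ are $O(\epsilon)$ in $L^2W^{1,6/5}$, because $P_cD\Phi$ and $P_cD(Y\Phi)$ are $O(|z|^2)$. Write $g(u)-g(\Phi)=Lw+F_1+F_2+F_3$, where
\begin{gather*}
F_1=(g'(\Phi)-L)w,\qquad F_2=g(\Phi+w)-g(\Phi)-g'(\Phi)w,\\
F_3=g(\Phi+w+v)-g(\Phi+w).
\end{gather*}
The functions $\Phi,w$ are $O(\epsilon)$ in $L^\infty$, and $\|w\|_{H^1}=\|\eta-v\|_{H^1}\lesssim\epsilon^{1/2}$. Since $g''(0)=0$, Taylor's formula and H\"older's inequality give
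\[
\|F_1\|_{W^{1,6/5}}\lesssim|z|\varrho\|w\|_{W^{1,\infty}},\qquad\|F_2\|_{W^{1,6/5}}\lesssim(|z|+\|w\|_{H^1})\|w\|^2_{W^{1,6}} .
\]
By Lemma \ref{thr}, both are $O(\epsilon)$ in $L^2(I)$. Next, $|F_3|\lesssim(\Phi^2+w^2+v^2+v^4)|v|$, and
\begin{align*}
\|\Phi^2v\|_{L^aL^{2,2}}&\lesssim\|z\|_{L^\infty}\|z\|_{L^{2K}}\|v\|_{L^2L^6}\lesssim\epsilon,\\
\|w^2v\|_{L^1L^2}&\le\|w\|_{L^4L^6}^2\|v\|_{L^2L^6}\lesssim\epsilon,\\
\|v^3\|_{L^1L^2}+\|v^5\|_{L^1L^2}&\le\|v\|_{L^\infty L^6}\|v\|^2_{L^2L^6}+\|v\|^5_{L^5L^{10}}\lesssim\epsilon .
\end{align*}
This proves \eqref{eqf2}. By Lemma \ref{thr}, $\|Lw\|_{L^2W^{1,6/5}}\lesssim\N+\epsilon$. Now \eqref{str}, applied to $f-f_w$, bounds $v$. Since $\|P_dF_3\|\lesssim\epsilon\|v\|_{L^6}$, \eqref{eqe} bounds $e$.
\end{proof}

\subsection{Estimate of the discrete variables}

\begin{proof}[Proof of Theorem \ref{mainbounds}]
By Lemma \ref{cont} it remains to prove $\N\lesssim\epsilon$. Energy conservation gives $\|f(0)\|_{L^2}+\|f(T)\|_{L^2}\lesssim\epsilon$. So, by \eqref{eqf2} and \eqref{str},
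\[
\Big\|\int_Ie^{\im tB}P_c(R+Lw)\,dt\Big\|_{L^2}\lesssim\epsilon .
\]
By Lemma \ref{thr} and \eqref{str}, replacing $w$ by $W(z)$ makes a negligible error. Let $\hat S$ and $\hat S_\lambda$ be the Fourier transforms of $1_IS(z)$ and $1_IS_\lambda(z)$. By \eqref{stone},
\begin{equation}\label{shell}
\Big(\int_m^\infty[\hat S(\tau)]_\tau^2d\tau\Big)^{1/2}\quad\text{is negligible.}
\end{equation}

Fix a frequency $\lambda>m$ of $S$, and note that $\|S_\lambda(z)\|_{L^2(I)}\lesssim\N$. Let $\delta$ be less than half the distance from $\lambda$ to $m$ and to the other frequencies of $S$. By Lemma \ref{conc}, $\hat S-\hat S_\lambda$ has $L^2$ norm at most $C_\delta\epsilon$ on $|\tau-\lambda|<\delta$. The same holds for $\hat S_\lambda$ on the complement. On the finite dimensional span of the coefficients of $S$, the seminorms $[\cdot]_\tau$ converge to $[\cdot]_\lambda$, uniformly on the unit ball, as $\tau\to\lambda$. Taking $\delta$ small, we conclude from \eqref{shell} and Plancherel that $\|[S_\lambda(z)]_\lambda\|_{L^2(I)}$ is negligible.

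By the second bound of Lemma \ref{conc}, $\|X^kS_\lambda(z)\|_{L^2(I)}$ is negligible for $1\le k\le K$. By Proposition \ref{profile},
\[
\|R_\lambda\|\lesssim[R_\lambda]_\lambda\lesssim[S_\lambda]_\lambda+|z|^{p-1}\alpha .
\]
Together with \eqref{FGR}, this shows that $\N$ itself is negligible. Hence $\N\lesssim\epsilon$.
\end{proof}

\subsection{End of the proof of Theorem \ref{main}}

All the estimates above now hold on $[0,\infty)$. Since $z\in L^{2K}$ and $\dot z$ is bounded, $z(t)\to0$. We take $A=\Phi(z)$. From $\alpha^2\lesssim\epsilon|z|^{p-1}\alpha$ and \eqref{disp} we get $\|w\|_{L^4L^\infty}\lesssim\|\alpha\|_{L^4}\lesssim\epsilon$. With $w=\eta-v$, this proves \eqref{bounds}.

The source in the equation of $f-f_w$ lies in $\Y$. By \eqref{str}, $e^{\im tB}(f-f_w)$ converges in $L^2$. By \eqref{disp} and density, $v(t)\to0$ in $L^4\cap L^6$. The same holds for $w$, which is bounded in $L^2$ and tends to $0$ in $L^\infty$. Thus $\int\beta(u)\,dx\to0$, and by energy conservation
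\begin{equation}\label{normlim}
\lim_{t\to\infty}\|f(t)\|_{L^2}\quad\text{exists.}
\end{equation}

The function $h(t)=e^{\im tB}f_w(t)=-\im\int_0^te^{\im sB}(R_m+R_{-m})\,ds$ is bounded in $L^2$. By \eqref{disp} it has a weak limit $h_\infty$, and
\[
|\jb{h(t),\overline{h_\infty-h(t)}}|\lesssim d(t):=\int_0^t\!\!\int_t^\infty\jb{s'-s}^{-3/2}\alpha(s)\alpha(s')\,ds'ds .
\]
Since $\alpha\in L^r$ with $r<4$,
\begin{align*}
\int_0^Td(t)\,dt&\le\int_0^\infty\frac{\min(\tau,T)}{\jb\tau^{3/2}}\int_0^T\alpha(s)\alpha(s+\tau)\,ds\,d\tau\\
&\lesssim T^{1/2}\,T^{1-2/r}=o(T).
\end{align*}
So $d(t_j)\to0$ along some sequence $t_j\to\infty$. Then $\|h(t_j)\|_{L^2}\to\|h_\infty\|_{L^2}$, and $h(t_j)\to h_\infty$ strongly. Hence $e^{\im tB}f(t)$ has a weak limit $f_+$, which is a strong limit along $t_j$. By \eqref{normlim} it is a strong limit as $t\to\infty$.

It follows that $u$ is asymptotic in the energy space to $y=\Re B^{-1}e^{-\im tB}f_+$, where $\|f_+\|_{L^2}\lesssim\epsilon$. If $f_+\in P_c\Sc$, then $Vy\in L^1_tL^2$ by \eqref{disp}, so $y$ is asymptotic to a free wave. The general case follows by density, since both linear flows are uniformly bounded on the energy space. \qed

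\section{Genericity of the nondegeneracy assumption}

\subsection{Potentials of limited smoothness}

\begin{lemma}\label{rough}
On an open cube $\Omega$ let $V=V_0+q(x_1)$, where $V_0$ is smooth and $q\in C^k$ is not $C^{k+1}$ on any interval. Let $\phi:\Omega\to\C^d$ be a continuous solution of
\[
\Delta\phi=(V-E)\phi+\sum_{l\ge2}N_l(\phi).
\]
Here $E$ is a constant matrix, the sum is finite, and $N_l$ is a homogeneous polynomial map of degree $l$. If $Q$ is a homogeneous polynomial and $Q(\phi)\equiv0$, then $(N_l\cdot\nabla Q)(\phi)\equiv0$ for each $l$.
\end{lemma}
\begin{proof}
Let $\partial'$ denote derivatives in $(x_2,x_3)$. These do not act on $q$, so interior $W^{2,s}$ estimates give $\partial'^\gamma\phi\in C^1$ for all $\gamma$. Solving the equation for $\partial_1^2\phi$, we find by induction that $\partial'^\gamma\phi\in C^{k+2}$.

Consider polynomials in indeterminates $a_\gamma,b_\gamma\in\C^d$ with coefficients in $C^\infty(\Omega)$. Substituting $a_\gamma=\partial'^\gamma\phi$ and $b_\gamma=\partial_1\partial'^\gamma\phi$ turns each of them into a $C^{k+1}$ function. Call a polynomial a \emph{relation} if this function vanishes identically. Under the substitution, $\partial_1$ acts as $D_0+qD_1$, where
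\[
D_0=\partial_{x_1}+\sum(b_\gamma\cdot\partial_{a_\gamma}+F_\gamma\cdot\partial_{b_\gamma}),\qquad D_1=\sum a_\gamma\cdot\partial_{b_\gamma},
\]
and $F_\gamma(x,a)$ represents $\partial'^\gamma\big((V_0-E-\partial_2^2-\partial_3^2)\phi+\sum N_l(\phi)\big)$.

If $f_0+qf_1=0$ with $f_0,f_1\in C^{k+1}$, then $f_1=0$, since otherwise $q=-f_0/f_1$ would be $C^{k+1}$ somewhere. Then $f_0=0$ as well. So $D_0$ and $D_1$ both preserve relations, and therefore so does
\[
[D_1,D_0]=\sum(a_\gamma\cdot\partial_{a_\gamma}-b_\gamma\cdot\partial_{b_\gamma}).
\]
Give weight $1$ to each $a_\gamma$ and weight $-1$ to each $b_\gamma$. It follows that the components of a relation of each fixed weight are relations. If $Q=Q(a_0)$ has degree $j$, the component of weight $j+l-1$ of the relation
\[
D_0^2Q=\nabla^2Q(b_0,b_0)+F_0\cdot\nabla Q
\]
is $N_l\cdot\nabla Q$.
\end{proof}

\subsection{Transversality}

The following definition covers the failure of both (b) and (c) in Proposition \ref{suff}.

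\begin{definition}
Given $m>0$ and $p\ge3$, a \emph{ladder} consists of a finite set $J\subset(0,m]$, a number $\Lambda\in(m,pm)$, and elements $\lambda_1,\dots,\lambda_N\in J\setminus\{m\}$, not necessarily distinct, with $N\in\D$. Writing $\bar J=J\cup\{\Lambda\}$, we require:
\begin{itemize}
\item[(L1)] $\lambda_1+\dots+\lambda_N=\Lambda$, and up to order this is the only sum of $N$ elements of $J$ which lies in $\bar J$;
\item[(L2)] $\lambda_1+\dots+\lambda_k\in J$ for $k\in\D$, $k<N$;
\item[(L3)] no $\lambda_i$ is a sum of two or more elements of $J$.
\end{itemize}
\end{definition}

Let $\Pi_{k\lambda}(U)$ be the sum of the products $U_{\tau_1}\cdots U_{\tau_k}$ over $\tau_i\in J$ with $\sum\tau_i=\lambda$. A \emph{localized solution} of the ladder is a continuous solution of
\begin{equation}\label{lad}
(-\Delta+V-E_\lambda)U_\lambda+P_\lambda(U)=0\quad(\lambda\in\bar J),\qquad P_\lambda=\sum_{k\ge p}g_k\Pi_{k\lambda},
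\end{equation}
with $E_\lambda=\lambda^2-m^2$, such that for some integer $\ell$
\begin{equation}\label{ell}
|U_\lambda|\le\ell\jb x^{-6}\ \ (\lambda\ne m),\qquad|U_m|\le\ell\jb x^{-1},\qquad\|U_{\lambda_i}\|_{L^\infty}\ge1/\ell .
\end{equation}
The condition on $U_m$ applies only if $m\in J$.

\begin{proposition}\label{noladder}
For $V$ in a residual subset of $\V$, no ladder has a localized solution, whatever $m$, $p$ and the real numbers $g_k$ with $g_p\ne0$.
\end{proposition}
\begin{proof}
\emph{Step 1: reduction to a closed set.} Number the elements of $\bar J$ increasingly. The \emph{type} of a ladder records $p$, the cardinality of $J$, the finitely many nonzero polynomials $\Pi_{k\lambda}$, the positions of the $\lambda_i$, and whether $m\in J$. There are countably many types. Fix a type and $\ell$.

We now treat the elements of $\bar J$ as labels. The $E_\lambda$ with $\lambda\neq m$, and the finitely many relevant $g_k$, become independent parameters, denoted by $\pi$; we keep $E_m=0$. Restrict $\pi$ to the compact set where $E_\Lambda$, $|g_p|$ and $-E_\lambda$ for $\lambda\in J\setminus\{m\}$ lie in $[1/\ell,\ell]$, and $|g_k|\le\ell$.

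Let $\B$ be the Banach space of continuous functions with finite norm $\|\jb x^5\cdot\|_{L^\infty}$; potentials are always real. We regard $U=(U_\lambda)_{\lambda\in J}$ as a point of the product of copies of $\B$ for $\lambda\ne m$ and of $C_0$ for $\lambda=m$. Since $\Lambda<pm$, each monomial of $P_\lambda$ has a factor other than $U_m$. So $P_\lambda$ maps this product smoothly into $\B$.

Let $\mathcal Z$ be the set of $(V,\pi,U)$, $V\in\B$, such that \eqref{lad}--\eqref{ell} hold for some $U_\Lambda$. By elliptic estimates and the Arzel\`a--Ascoli theorem, the projection $\mathcal Z\to\B$ is proper. Its image $\mathcal K$ is therefore closed. It suffices to show that $\mathcal K\cap\V$ has empty interior in $\V$.

Take $V_0\in\V$ and cubes $\Omega\Subset\Omega'$. A given neighborhood of $V_0$ contains $V_0+h$ for all $h\in C_c^\infty(\Omega')$ with $\|h\|_{C^k}<\delta$, for some $k$ and $\delta$. Let $V_*=V_0+\chi q(x_1)$, where $\chi\in C_c^\infty(\Omega')$ equals $1$ on $\Omega$, $q$ is as in Lemma \ref{rough}, and $\|\chi q\|_{C^k}<\delta/2$. We will find arbitrarily small $h\in C_c^\infty(\Omega)$ with $V_*+h\notin\mathcal K$. Since $\mathcal K$ is closed in $\B$, mollifying $\chi q+h$ then finishes the proof.

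\emph{Step 2: local equations.} Fix a point of $\mathcal Z$ above $V_*$. The equations \eqref{lad} with $\lambda\in J$ read
\begin{equation}\label{int}
U_\lambda+(-\Delta-E_\lambda)^{-1}(VU_\lambda+P_\lambda(U))=0 .
\end{equation}
Their derivative in $U$ is triangular, with diagonal entries of the form identity plus compact. So it is Fredholm. Project \eqref{int} onto its range and apply the implicit function theorem. We find that all nearby solutions have the form $U=\mathcal U(V,y)$, with $\mathcal U$ of class $C^1$. Here $y\in\R^d$ consists of $\pi$ and of coordinates on the kernel. Moreover, for $h$ in a subspace $\mathcal H\subset C_c^\infty(\Omega,\R)$ of finite codimension, $\dot U=D_V\mathcal U\,h$ solves, at the base point, the full linearized system
\begin{equation}\label{lin}
(-\Delta+V_*-E_\lambda)\dot U_\lambda+DP_\lambda(U)\dot U=-hU_\lambda\qquad(\lambda\in J).
\end{equation}

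Let $\psi_\theta(V,E)$, $\theta\in S^2$, $E>0$, be the distorted plane waves:
\[
\psi_\theta=e^{\im\sqrt E\theta\cdot x}-(-\Delta-E-\im0)^{-1}V\psi_\theta .
\]
This Fredholm equation is uniquely solvable, since there are no positive eigenvalues \cite{Ag}. By the explicit kernel of the resolvent, $\psi_\theta$ is $C^1$ in $(V,E)$ with values in $\jb x^{3/2}L^\infty$. The $\psi_\theta$ differ from plane waves by elements of $C_0$, so they are bounded and linearly independent. For a finite combination $\psi=\sum c_\theta\psi_\theta$ with constant coefficients, set
\[
\mathcal A_\psi(V,y)=\Re\jb{P_\Lambda(\mathcal U(V,y)),\psi(V,E_\Lambda)} .
\]
By the equation for $U_\Lambda$ and integration by parts, all the $\mathcal A_\psi$ vanish on $\mathcal Z$ near the base point.

\emph{Step 3: the derivative.} At the base point set $\Psi_\Lambda=\psi$ and consider the adjoint system
\begin{equation}\label{adj}
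(-\Delta+V_*-E_\lambda)\Psi_\lambda+\sum_{\tau\in\bar J}\partial_{U_\lambda}P_\tau(U)\,\Psi_\tau=0\qquad(\lambda\in J).
\end{equation}
In integral form it is a triangular Fredholm system on $C_0^J$. Indeed, for $\lambda=m$ only $\tau=\Lambda$ contributes, with a coefficient in $\B$. So for $\psi$ in a subspace of finite codimension it has a solution, which we choose linearly in $\psi$.

Pairing \eqref{lin} with $\Psi_\lambda$ and summing over $J$ gives
\[
\jb{DP_\Lambda\dot U,\psi}=\sum_{\lambda\in J}\jb{hU_\lambda,\Psi_\lambda}.
\]
For $\lambda=m$ the integration by parts is justified because $\dot U_m,\Psi_m\in(-\Delta)^{-1}\B$. The derivative $\dot\psi$ in the direction $h$ is bounded and solves $(-\Delta+V_*-E_\Lambda)\dot\psi=-h\psi$. By the equation for $U_\Lambda$, $\jb{P_\Lambda,\dot\psi}=\jb{hU_\Lambda,\psi}$. Thus
\begin{equation}\label{der}
D_V\mathcal A_\psi\,h=\Re\jb{h,Q},\qquad Q=\sum_{\lambda\in\bar J}U_\lambda\Psi_\lambda,\qquad h\in\mathcal H .
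\end{equation}

\emph{Step 4: the map $\psi\mapsto Q|_\Omega$ is injective.} Suppose $Q=0$ on $\Omega$. The vector $\phi=(U_\lambda,\Psi_\lambda)_{\lambda\in\bar J}$ solves a system as in Lemma \ref{rough}, with $N_p\cdot\nabla=g_p\mathcal L$, where
\[
\mathcal L=\sum_\lambda\Pi_{p\lambda}\,\partial_{U_\lambda}+\sum_{\lambda,\tau}\Psi_\tau\,(\partial_{U_\lambda}\Pi_{p\tau})\,\partial_{\Psi_\lambda}.
\]
Hence $\mathcal L^jQ=0$ on $\Omega$ for all $j$. Take $j$ with $N=1+j(p-1)$.

The polynomial $\mathcal L^jQ$ is a combination, with nonnegative coefficients, of monomials $\Psi_\tau U_{\tau_1}\cdots U_{\tau_N}$ with $\sum\tau_i=\tau$. By (L1) the only such monomial is $\Psi_\Lambda U_{\lambda_1}\cdots U_{\lambda_N}$. Its coefficient is positive, since by (L2) it is obtained from $\Psi_\Lambda U_\Lambda$ by splitting off $p-1$ factors at a time. So
\[
\psi\,U_{\lambda_1}\cdots U_{\lambda_N}=0\quad\text{on }\Omega .
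\]
By (L3) and \eqref{ell}, the $U_{\lambda_i}$ are nonzero eigenfunctions. By unique continuation, each is nonzero on a dense open set. Therefore $\psi$ vanishes on $\Omega$, and then everywhere.

\emph{Step 5: conclusion.} By Step 4, the functionals \eqref{der} span an infinite dimensional space, even after restriction to $\mathcal H$. Choose $d+1$ of them which are independent on a finite dimensional space $\mathcal F_0\subset\mathcal H$. The $V$-derivatives of the corresponding $\mathcal A_\psi$ remain independent on $\mathcal F_0$ in a neighborhood of the base point.

Let $\mathcal F\supset\mathcal F_0$ be any finite dimensional subspace of $C_c^\infty(\Omega,\R)$. In that neighborhood, the common zeros of these $d+1$ functions in $(V_*+\mathcal F)\times\R^d$ form a $C^1$ manifold of dimension $\dim\mathcal F-1$. Its projection to $V_*+\mathcal F$ has measure zero.

Cover the compact fiber of $\mathcal Z$ above $V_*$ by finitely many such neighborhoods, and let $\mathcal F$ be the sum of their spaces $\mathcal F_0$. By properness, they also cover the fibers above all $V$ near $V_*$. So $V_*+h\notin\mathcal K$ for almost every small $h\in\mathcal F$.
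\end{proof}

\subsection{End of the proof of Theorem \ref{generic}}

\begin{lemma}\label{arith}
For $V$ in a residual subset of $\V$, (H2) holds and, at every admissible threshold mass, the $\omega_j$ are rationally independent.
\end{lemma}
\begin{proof}
Condition (H2) means that $1+(-\Delta)^{-1}V$ is invertible on $C_0$. It is open, and it holds for $tV$ outside a discrete set of $t$. Where it holds, $n$ is locally constant by the Birman--Schwinger principle. A multiple eigenvalue is split by a small $h\in C_c^\infty$ for which the matrix $\jb{h\varphi_i,\varphi_j}$ on its eigenspace is not scalar. So (H2) and simplicity hold on a dense open set.

On this set the eigenvalues $E_j$ of $-\Delta+V$ have differentials $h\mapsto\jb{h,\varphi_j^2}$. By \cite{FH}, $\sup\{b:e^{b|x|}\varphi_j\in L^2\}=|E_j|^{1/2}$. These rates are distinct, so the $\varphi_j^2$ are linearly independent. Hence $V\mapsto(E_j)\in\R^n$ is continuous and open.

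For $\mu,\nu\in\Z^n$ with $\nu\ne0$, the equations $\omega\cdot\mu=m$ and $\omega\cdot\nu=0$ define a subspace of $\R^{n+1}$ of dimension $n-1$. Its image under $(\omega,m)\mapsto(\omega_j^2-m^2)_j$ is a countable union of compact null sets in $\R^n$. The preimage of this image in $\V$ is meager. We remove these sets for all $n,\mu,\nu$.
\end{proof}

Let $\V_0$ be the intersection of the residual sets of Proposition \ref{noladder} and Lemma \ref{arith}. Let $V\in\V_0$, let $m$ be admissible, and assume (H6*).

Suppose first that $m$ is a threshold mass, so that the $\omega_j$ are rationally independent. Given $\mu\in M$, set $N=|\mu|$, $\Lambda=\omega\cdot\mu$ and
\[
J=\{\omega\cdot\nu:0\ne\nu\le\mu,\ |\nu|\le N-p+1\}.
\]
Let $\lambda_1,\dots,\lambda_N$ list each $\omega_j$ exactly $\mu_j$ times. By \eqref{min}, $J\subset(0,m]$ and $\Lambda\le m+(p-1)\omega_n<pm$. Rational independence gives (L1) and (L3), and (L2) is clear. If $[G_\mu]_\Lambda=0$, then the $\phi_\nu$ of \eqref{rec}, together with the function $U_\Lambda\in\Sc$ given by Lemma \ref{homo}(2), form a localized solution. This is excluded, so condition (b) of Proposition \ref{suff} holds.

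Suppose now that $m$ is not a threshold mass, and that $\sum e^{-\im\lambda t}U_\lambda$ is a nonzero formal solution as in (c). Its first nonzero coefficient $U_{\lambda_0}$ is an eigenfunction, so $\lambda_0<m$. Let $N$ be the least element of $\D$ with $N\lambda_0>m$. Set
\[
\Lambda=N\lambda_0,\qquad J=\Gamma\cap[\lambda_0,(N-p+1)\lambda_0],\qquad\lambda_1=\dots=\lambda_N=\lambda_0 .
\]
Since $(N-p+1)\lambda_0\le m$, this is a ladder. In a nonzero product of at least $p$ coefficients with total frequency at most $\Lambda$, all the frequencies lie in $J$. So $(U_\lambda)_{\lambda\in\bar J}$ is a localized solution. This is excluded, so condition (c) holds.

In both cases Proposition \ref{suff} gives (H7*). \qed

\begin{thebibliography}{99}
\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa (4) 2 (1975).
\bibitem{AS} X. An, A. Soffer, \emph{Fermi's golden rule and $H^1$ scattering for nonlinear Klein-Gordon equations with metastable states}, arXiv:1510.06485.
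\bibitem{BC} D. Bambusi, S. Cuccagna, \emph{On dispersion of small energy solutions of the nonlinear Klein Gordon equation with a potential}, Amer. J. Math. 133 (2011); arXiv:0908.4548.
\bibitem{CM} S. Cuccagna, M. Maeda, \emph{Coordinates at small energy and refined profiles for the nonlinear Schr\"odinger equation}, arXiv:2004.01366.
\bibitem{CMS} S. Cuccagna, M. Maeda, S. Scrobogna, \emph{Small energy stabilization for 1D nonlinear Klein Gordon equations}, arXiv:2206.08012.
\bibitem{FH} R. Froese, I. Herbst, \emph{Exponential bounds and absence of positive eigenvalues for $N$-body Schr\"odinger operators}, Comm. Math. Phys. 87 (1982).
\bibitem{GV} J. Ginibre, G. Velo, \emph{The global Cauchy problem for the non linear Klein-Gordon equation}, Math. Z. 189 (1985).
\bibitem{KK} A. I. Komech, A. A. Komech, \emph{Global attractor for a nonlinear oscillator coupled to the Klein-Gordon field}, Arch. Ration. Mech. Anal. 185 (2007).
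\bibitem{KM} M. Kowalczyk, Y. Martel, \emph{Kink dynamics under odd perturbations for $(1+1)$-scalar field models with one internal mode}, preprint (2022).
\bibitem{LP} T. L\'eger, F. Pusateri, \emph{Internal modes and radiation damping for quadratic Klein-Gordon in 3D}, arXiv:2112.13163.
\bibitem{LLY1} Z. Lei, J. Liu, Z. Yang, \emph{Energy transfer, weak resonance, and Fermi's golden rule in Hamiltonian nonlinear Klein-Gordon equations}, arXiv:2201.06490.
\bibitem{LLY2} Z. Lei, J. Liu, Z. Yang, \emph{Energy transfer and radiation in Hamiltonian nonlinear Klein-Gordon equations: general case}, arXiv:2307.16191.
\bibitem{Si} I. M. Sigal, \emph{Nonlinear wave and Schr\"odinger equations I. Instability of periodic and quasiperiodic solutions}, Comm. Math. Phys. 153 (1993).
\bibitem{SW} A. Soffer, M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. 136 (1999).
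\bibitem{T} T. Tao, \emph{A (concentration-)compact attractor for high-dimensional non-linear Schr\"odinger equations}, Dyn. Partial Differ. Equ. 4 (2007).
\bibitem{U} K. Uhlenbeck, \emph{Generic properties of eigenfunctions}, Amer. J. Math. 98 (1976).
\bibitem{Y} K. Yajima, \emph{The $W^{k,p}$-continuity of wave operators for Schr\"odinger operators}, J. Math. Soc. Japan 47 (1995).
\end{thebibliography}
\end{document}
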